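# Infinitely many solutions of the Brezis–Nirenberg problem in low dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in dimensions 4 and 5 the Brezis–Nirenberg problem has infinitely many sign-changing solutions on every smooth bounded domain, for every $\lambda>0$. In dimension 6 we obtain infinitely many solutions on every domain when $\lambda\le\frac23\lambda_1$, and for each $\lambda>0$ on an open dense set of domains. Without symmetry, infinite multiplicity was known only in dimensions at least 7.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a bounded domain with $C^4$ boundary and first Dirichlet eigenvalue $\lambda_1$. For $\lambda>0$ consider
$$-\Delta u=\lambda u+|u|^{\frac4{N-2}}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\tag{BN}$$
with energy functional $J$. Let $E^-$ be the span of the eigenfunctions with eigenvalue at most $\lambda$. A *ground state* is a minimizer of $J$ on
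$$\mathcal N=\{u\in H_0^1\setminus E^-:\ J'(u)=0\text{ on }\mathbb Ru+E^-\}.$$
Ground states solve (BN). They exist if $N\ge5$, and if $N=4$ and $\lambda$ is not an eigenvalue [4, 19].

**Previous results.** For $N\ge7$, Devillanova and Solimini [9] proved that (BN) has infinitely many solutions for all $\Omega$ and $\lambda$. Schechter and Zou [17] obtained infinitely many sign-changing ones. Both proofs rest on a compactness theorem that fails in low dimensions; see [1]. For example, when $N=6$, Pistoia and Vaira [15] constructed blow-up on top of a solution $u_0$ with $2\max u_0=\lambda$.

For $N=4,5,6$ and general domains, only finite lower bounds on the number of solutions were known [5, 6, 7]. For general $\lambda$ they give about $(N+1)/2$ pairs. When $N=4$, the existence of even one nontrivial solution at every eigenvalue was proved only recently, by He, Liu, Wei and Wu [12]. Infinite multiplicity was known under symmetry assumptions: see [11] for $N\ge4$ and [18] for the three-dimensional ball.

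Whether a general domain carries infinitely many sign-changing solutions when $N\le6$ is Open Question 4 of Li, Vaira, Wei and Wu [13]. Their Question 2 asks for arbitrarily large energy.

**Theorem 1.** *Let $N\in\{4,5\}$. For every $\Omega$ and every $\lambda>0$, (BN) has infinitely many sign-changing solutions. Their energies are unbounded, except possibly when $\lambda\ge\lambda_1$ and there are infinitely many ground states.*

**Theorem 2.** *Let $N=6$.*

*(a) For every $\Omega$ and $0<\lambda\le\frac23\lambda_1$, (BN) has infinitely many solutions.*

*(b) For every $\lambda>0$ there is a set of domains, open and dense under $C^4$ deformations, on which (BN) has sign-changing solutions of arbitrarily large energy.*

We do not treat $N=3$, nor the remaining domains when $N=6$ and $\lambda>\frac23\lambda_1$. Both theorems rest on the following construction.

**Theorem 3.** *Let $N\in\{4,5,6\}$, and assume one of the following.*

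*(i) $\mathcal K=\{u_*\}$, where $u_*\ne0$ is a nondegenerate solution, or a ground state isolated among ground states. If $N=6$, also $2\|u_*\|_\infty>\lambda$.*

*(ii) $N\le5$, $\lambda<\lambda_1$, and $\mathcal K$ is the set of positive ground states.*

*(iii) $N=4$, $\lambda$ is an eigenvalue, and $\mathcal K=\{0\}$.*

*Then for every large odd multiple $k$ of 3 there is a sign-changing solution $u_k$ with $J(u_k)\ge ck$, and $\operatorname{dist}_{L^2}(u_k,\mathcal K)\to0$.*

**The idea.** The crown solution of del Pino, Musso, Pacard and Pistoia [8] is a bubble with $k$ satellites of opposite sign along a great circle. We replace *one satellite by the whole domain $\Omega$*, carrying a background solution. Seen from $\Omega$, the other bubbles form a small cluster whose size is determined by $k$. The term $\lambda u$ drives this cluster to a critical point of the background. When $N=6$ it also changes one coefficient of the reduced energy, and this coefficient is positive exactly above the threshold of [15].

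Using the number of bubbles as the parameter goes back to Wei and Yan [20]. Crowns were used for (BN), in a different way, in [18]. The Fourier inequality in Lemma 10 also underlies the nondegeneracy theorem of Musso and Wei [14]. The competition between $\lambda$ and the weak limit in dimension six appears in Druet [10].

## 2. Setting

Put $m=N-2$ and $\zeta=\sum_{l\ge1}l^{-m}$. In Sections 2–6 we multiply $u$ by a constant so that the nonlinearity is $f(s)=Nm|s|^{4/m}s$, with primitive $F$. The six-dimensional condition becomes $48\|u_*\|_\infty>\lambda$.

The function $U=(1+|y|^2)^{-m/2}$ solves $-\Delta U=f(U)$. Set $\kappa=\int f(U)=m|S^{N-1}|$ and $\mathcal L_v=-\Delta-\lambda-f'(v)$. Let $G$ be the inverse of the Dirichlet Laplacian $-\Delta$.

Throughout, $\varepsilon=1/k$ and $\langle j\rangle=1+\operatorname{dist}(j,k\mathbb Z)$. Unmarked sums run over $0\le j<k$. Implied constants are independent of $k$, and $o(1)$ refers to $k\to\infty$.

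### Backgrounds

Let $E$ be the span of finitely many eigenfunctions, possibly none, with $L^2$ projection $\Pi$. A *background family* is a $C^1$ map $z\mapsto v_z\in C^2(\bar\Omega)\cap H^1_0$, defined on an open subset of $E$, such that
$$\Pi v_z=z,\qquad \gamma_z:=-\Delta v_z-\lambda v_z-f(v_z)\in E,$$
$$\varphi\in H^1_0,\quad \Pi\varphi=0,\quad \mathcal L_{v_z}\varphi\in E\quad\Longrightarrow\quad\varphi=0.\tag{2.1}$$
The function $I(z)=J(v_z)$ is $C^2$, since $\nabla I=\gamma_z$.

Given $z$ and $\xi\in\Omega$, write $v=v_z$ and $A=v(\xi)$. Put $\tau=0$ if $N\le5$ and $\tau=\lambda/(48A)$ if $N=6$. Set $\beta_0=(1-\tau)/(1+\tau)$, and $\beta_j=1$ for $0<j<k$.

### Configurations

A *chain* $a=(p,\ell,\eta)$ consists of $k$-periodic sequences $p_j>0$, $\ell_j>0$ and $\eta_j\in\mathbb R^{N-1}$, with $\eta_0=\eta_{k/3}=0$. We use the norm
$$\|a\|^2=\sum_j\big(p_j^2+\ell_j^2+|\eta_{j+1}-\eta_j|^2\big)$$
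and put $a_*=(1,1,0)$. A configuration $(z,\xi,R,a)$, with $R\in SO(N)$, is *admissible* if:

- $z$ lies in a fixed compact set, $\operatorname{dist}(\xi,\partial\Omega)\gtrsim1$, and $A\gtrsim\|v\|_{C^3}$;
- $A\gtrsim\varepsilon^{3/4}$ if $N=4$, $A\gtrsim1$ if $N=5$, and $1-\tau\gtrsim1$ if $N=6$;
- $\|a-a_*\|\lesssim1$ and $p_j,\ell_j\gtrsim1$.

All estimates are uniform once these constants are fixed.

Let $y_0=0$, $y_{j+1}=y_j+\ell_j$, $y_{ij}=|y_i-y_j|$ and $L=y_k$. On the sphere $\mathbb S\subset\mathbb C\times\mathbb R^{N-1}$ of radius $\frac12$ define points and weights
$$\omega_j=\tfrac12\Big(n_je^{2\pi \mathrm iy_j/L},\tfrac{2\pi}L\eta_j\Big),\qquad n_j=\Big(1-\tfrac{4\pi^2}{L^2}|\eta_j|^2\Big)^{1/2},\qquad q_j=\frac{p_j}{2\zeta}\Big(\frac\pi L\Big)^m.$$
Then $L=k+O(\sqrt k)$, $|\eta_j|\lesssim\langle j\rangle^{1/2}$ and $|\omega_i-\omega_j|\asymp\varepsilon\langle i-j\rangle$ for $i\not\equiv j$.

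Define $\mu$ by $q_0=(1+\tau)A\mu^{m/2}$. Identify $\mathbb S$ with $\mathbb R^N\cup\{\infty\}$ by stereographic projection from $\omega_0$, followed by $y\mapsto\xi+\mu Ry$. With $h(x)=\mu/(\mu^2+|x-\xi|^2)$, the spherical volume and chordal distance are
$$dV=h^Ndx,\qquad d(x,x')=\sqrt{h(x)h(x')}\,|x-x'|,\qquad d(x,\infty)=\sqrt{\mu h(x)}.$$
For $0<j<k$ let $x_j$ correspond to $\omega_j$, and put $\mu_j=q_j^{2/m}/h(x_j)$ and $\sigma_j=1$. Put $x_0=\xi$, $\mu_0=\mu$ and $\sigma_0=-1$. The approximate solution is
$$W=v+\sum_j\sigma_jU_j,\qquad U_j=\mu_j^{-m/2}U\big((x-x_j)/\mu_j\big).$$
Note that $U_0=h^{m/2}$. With $r=\mu/\varepsilon$,
$$\varepsilon\lesssim r\lesssim\varepsilon^{1/4},\qquad r\asymp\varepsilon\ \text{ if }N\ge5,\qquad |x_j-\xi|\lesssim r\langle j\rangle^{-1},\qquad \mu_j\asymp\mu\langle j\rangle^{-2}.\tag{2.2}$$

### Weights

In the following weights, the index 0 refers to $\omega_0=\infty$, that is, to the background. On $\Omega$ set
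$$d_0=d(\cdot,\infty),\quad t_0=\mu/d_0;\qquad d_j=d(\cdot,x_j)+\varepsilon^2,\quad t_j=\varepsilon^2/d_j\quad(j\ge1).$$
For all $j$ put $b_j=\varepsilon/d_j$. Then $d_j\gtrsim\varepsilon^2$, $t_0=rb_0=(\mu^2+|x-\xi|^2)^{1/2}$, $h^{-1}=t_0/d_0$, and
$$A\asymp U_0b_0^m,\qquad U_j\asymp U_0b_j^m\quad(j\ge1).\tag{2.3}$$
For the last relation put $\nu_j=q_j^{2/m}\asymp\varepsilon^2$. Then
$$\nu_j(U_0/U_j)^{2/m}=d(x,x_j)^2+\big(\nu_jd_0(x)/d_0(x_j)\big)^2,$$
and $\nu_jd_0(x)/d_0(x_j)=\nu_j+O(\varepsilon\, d(x,x_j))$.

At any point, after the largest $b_j$ is omitted, the others satisfy $\sum b_j^2\lesssim1$ and $\sum b_j\lesssim\log k$. The full sum satisfies $\sum b_j^2\gtrsim b_0\gtrsim\varepsilon$, because $\gtrsim d_0/\varepsilon$ indices have $d_j\lesssim d_0$. Put
$$\bar W=A+\sum U_j,\qquad\psi=\sum t_j,\qquad\Psi=\sum t_jd_j^{-2},$$
$$K=1+\sum t_j^2d_j^{-2},\qquad\Theta_1=h^{-2}+\sum(b_j^2+b_j^4).$$
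The preceding facts give
$$\psi\lesssim1,\qquad U_0\psi=o(\bar W),\qquad 1+\bar W^{4/m}\lesssim h^2K,\qquad K\psi\lesssim\Theta_1\lesssim\Psi.\tag{2.4}$$

Fix a small $c_1>0$ and let $D_j=B(x_j,\rho_j)$, where $\rho_0=r/c_1$ and $\rho_j=c_1\varepsilon/h(x_j)$ for $j\ge1$. The balls $2D_j$, $j\ge1$, are disjoint and lie in $\frac12D_0$. Put $A_0=A$ and $A_j=U_0(x_j)$ for $j\ge1$. On $\partial D_j$ we have $d_i\asymp\varepsilon\langle i-j\rangle$, $U_0\asymp A_j$ and $\rho_jh\asymp\varepsilon$. Also
$$\rho_j\asymp r\langle j\rangle^{-2},\qquad A_j\asymp A\langle j\rangle^m,\qquad A_j^2\rho_j^m\asymp\varepsilon^m.\tag{2.5}$$

Finally let $\mathcal I_sg(x)=\int_\Omega d(x,x')^{s-N}g(x')\,dV(x')$ for $s=1,2$. The usual convolution estimate reads
$$\mathcal I_s(d_j^{-\alpha})\lesssim d_j^{s-\alpha}\qquad(s\le\alpha\le N),\tag{2.6}$$
with an extra factor $\log k$ when $\alpha\in\{s,N\}$. We also have
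$$|x-x'|^{-1}=\frac{h(x)d_0(x')}{d_0(x)d(x,x')}\le h(x)\Big(\frac1{d(x,x')}+\frac1{d_0(x)}\Big).$$
So if $|g|\le h^2U_0\Theta$, the standard bounds on the Green function give
$$|Gg|\lesssim U_0\,\mathcal I_2\Theta,\qquad|\nabla Gg|\lesssim hU_0\big(\mathcal I_1\Theta+d_0^{-1}\mathcal I_2\Theta\big).\tag{2.7}$$

## 3. Finite-dimensional reduction

Let $Z_0=y\cdot\nabla U+\frac m2U$ and $Z_l=\partial_lU$ for $1\le l\le N$. These span the finite-energy kernel of $-\Delta-f'(U)$ [3]. Fix a nonzero radial $\chi\ge0$ in $C_c^\infty(B_1)$, and put
$$\chi_l=\chi Z_l,\qquad\chi_{jl}=\mu_j^{-(N+2)/2}\chi_l\big((x-x_j)/\mu_j\big).$$
For $\phi\in C(\bar\Omega)$, $c=(c_{jl})$ and $e\in E$, define
$$\|(\phi,c,e)\|_*=\sup\frac{|\phi|}{U_0\psi}+\max_l\frac{|c_{0l}|}{\varepsilon}+\max_{j\ge1,\,l}\frac{|c_{jl}|}{\varepsilon^m}+\frac{|e|}{\mu^{m/2}}.$$
Write $S_j=\sum_lc_{jl}\chi_{jl}$ and $S=\sum_jS_j$. If the norm is $O(1)$, then $|S|+|e|\lesssim h^2U_0\Theta_1$.

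**Proposition 4.** *For large $k$ and each admissible configuration there is $(\phi,c,e)$ of norm $O(1)$ such that $u=W+\phi$ vanishes on $\partial\Omega$ and*
$$-\Delta u-\lambda u-f(u)=S+\gamma_z+e,\qquad\Pi u=z,\qquad\int(u-\sigma_jU_j)\chi_{jl}=0.\tag{3.1}$$
*It is unique in any fixed large ball of the norm. The function $u$ depends in a $C^1$ way on the parameters $(z,(x_j,\mu_j)_j)$.*

*Proof.* **The error.** Let
$$\mathcal R=\lambda(W-v)+f(W)-f(v)-\sum\sigma_jf(U_j).$$
Expand $f$ around the dominant summand of $W$ and use (2.3). The terms involving $f$ are $O(h^2U_0\max b_j^4)$ where $\max b_j\ge1$, and $O(h^2U_0\sum b_j^2)$ elsewhere.

Next, $W-v=O(U_0)$, apart from the summand $U_j$ on $D_j$, $j\ge1$. There $U_j/(h^2U_0)\asymp(r/\varepsilon)^2\langle j\rangle^{-4}b_j^m$, which is $O(\Theta_1)$ if $N\ge5$. In all cases
$$|\mathcal R|\lesssim h^2U_0(\Theta_1+\Theta_2),\qquad\Theta_2=r^2\sum_{j\ge1}\langle j\rangle^{-4}d_j^{-2}\mathbf 1_{D_j}.$$
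We have $\mathcal I_2(d_j^{-2}\mathbf 1_{D_j})\lesssim\min(1,b_j)^2\log k$ and $\min(1,b_j)\lesssim\langle j\rangle\min(1,b_0)$. Hence
$$\mathcal I_2\Theta_2\lesssim r^2\min(1,b_0)^2\log k\lesssim t_0.\tag{3.2}$$
Since $\mathcal I_2\Psi\lesssim\psi$ by (2.6), it follows that $|G\mathcal R|\lesssim U_0\psi$.

Let $H$ be the harmonic function equal to $-W$ on $\partial\Omega$. Then $\|H\|_{C^1}\lesssim\mu^{m/2}=U_0t_0^m\lesssim U_0\psi$. Also $|\Pi(W-v)|\lesssim\mu^{m/2}$. By (2.3), $\int(W-\sigma_jU_j)\chi_{jl}$ is $O(\varepsilon^m)$ for $j\ge1$, and $O(k\varepsilon^m)=O(\varepsilon)$ for $j=0$.

**The linear problem.** Consider
$$\mathcal T(\phi,c,e)=\Big(\phi-G\big[(\lambda+f'(W))\phi+S+e\big],\ \big({\textstyle\int}\phi\chi_{jl}\big)_{jl},\ \Pi\phi\Big).$$
It is Fredholm of index zero. It is uniformly bounded in $\|\cdot\|_*$, by (2.4), (2.7) and $\|\psi\|_{L^2(dV)}\lesssim\varepsilon$. We claim that its inverse exists and is uniformly bounded.

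Otherwise, along a sequence $k\to\infty$, there are triples of norm 1 whose images tend to 0. Replace $\phi$ by the term $G[\cdots]$, which changes it by $o(U_0\psi)$. Elliptic estimates allow us to take three kinds of subsequential limits.

1. For any indices $j=j(k)\ge1$, the functions $\varepsilon^{-m}\mu_j^{m/2}\phi(x_j+\mu_jy)$ converge locally uniformly to some $\varphi=O((1+|y|)^{-1})$ satisfying
$$-\Delta\varphi=f'(U)\varphi+\sum\bar c_l\chi_l,\qquad\int\varphi\chi_l=0,\tag{3.3}$$
where $\bar c_l=\lim c_{jl}/\varepsilon^m$. Iterating the Newtonian representation gives $\varphi=O(U)$. Testing with $Z_l$ gives $\bar c=0$, and then $\varphi=0$.

2. The points $\omega_j$ accumulate on a great circle $\Gamma$. Off $\Gamma$, the functions $\phi/(\varepsilon U_0)$ converge locally uniformly to a function $\varphi/U$ bounded by $C\log(2/\operatorname{dist}(\cdot,\Gamma))$. Here $\varphi$ solves the equation in (3.3) off $\Gamma$, with $\bar c_l=\lim c_{0l}/\varepsilon$. The constraints pass to the limit because $\psi/\varepsilon$ is bounded in $L^2(dV)$. Since $\Gamma$ has codimension at least 3, the logarithmic singularity is removable on $\mathbb S$. So $\varphi=O(U)$, and again $\varphi=0$ and $\bar c=0$.

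3. Let $\bar\xi=\lim\xi$ and $\bar v=\lim v$. Locally uniformly on $\bar\Omega\setminus\{\bar\xi\}$, the functions $\phi/\mu^{m/2}$ converge to some $\varphi=O(|x-\bar\xi|^{3-N})$. The singularity is removable, $\mathcal L_{\bar v}\varphi=\lim e/\mu^{m/2}$, and $\Pi\varphi=0$. By (2.1), both limits vanish.

Thus the normalized multipliers tend to zero. Moreover, for fixed $\delta>0$, $\phi=o(U_0\psi)$ uniformly on all the sets $\{t_j\ge\delta\}$ and on $\{\min_jd_j\ge\delta\}$. In particular $t_j|\phi|/U_0\le C\delta+o(1)$ everywhere.

Where $\min_j d_j<\delta$, we have $\Psi\gtrsim\varepsilon\delta^{-2}$. Separating the terms with $d_j\le\delta$ then gives $\psi\le\delta^2\Psi+C\varepsilon/\delta\lesssim\delta\Psi$. Altogether
$$K|\phi|\le(C\delta+o(1))\,U_0\Psi\quad\text{in }\Omega.$$
By (2.7), $|\phi|\le(C\delta+o(1))U_0\psi$. For small $\delta$ this contradicts the normalization.

**The nonlinear problem.** Since $4/m\ge1$, (2.4) gives $|f'(W+\phi)-f'(W)|=o(h^2K)$ whenever $|\phi|\lesssim U_0\psi$. So the nonlinear remainder has Lipschitz constant $o(1)$ on bounded sets of $\|\cdot\|_*$. The contraction principle and the implicit function theorem finish the proof. ∎

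Put $w=u-v$ and $\vartheta_j=\varepsilon\log k+r\langle j\rangle^{-2}$. Note that $|w|\lesssim\sum U_j\lesssim\max U_j$.

**Lemma 5.** *(a) On $\partial D_j$, $|\phi|\lesssim\vartheta_jA_j$ and $\rho_j|\nabla\phi|\lesssim\vartheta_jA_j/\langle j\rangle$.*

*(b) If $N=4$, then $\|w\|_2^2\asymp\mu^2\log k$. If $N\ge5$, then $\|w\|_2^2=(1+o(1))\|U\|_2^2\sum\mu_j^2$. In all cases $\int|x-\xi|w^2=o(\|w\|_2^2)$.*

*Proof.* (a) We have $\phi=H+G(-\Delta\phi)$, and $|\Delta\phi|\lesssim h^2U_0(\Theta_1+\Theta_2)$ by (2.4). On $\partial D_j$, (2.6) and (3.2) give
$$\mathcal I_2(\Theta_1+\Theta_2)\lesssim(\varepsilon+r^2\langle j\rangle^{-2})\log k,\qquad\varepsilon\mathcal I_1\Theta_1\lesssim(\varepsilon^2+r^2\langle j\rangle^{-3})\log k.$$
Directly, $\varepsilon\mathcal I_1\Theta_2\lesssim r^2\sum_i\langle i\rangle^{-4}\langle i-j\rangle^{-3}\lesssim r^2\langle j\rangle^{-3}$. Now use (2.7) and the bound on $H$.

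(b) We have $|\phi|\lesssim U_0t_0+\varepsilon\log k\sum U_j$, so $\|\phi\|_2=o(\mu)$ if $N\ge5$. In that case the series $\sum\|U_j\|_2/\mu$ is dominated by $C\sum\langle j\rangle^{-2}$. Any two bubbles with bounded $\langle i\rangle,\langle j\rangle$ are at distance $\gtrsim r\gg\mu$, so the cross terms are $o(\mu^2)$.

If $N=4$, the upper bound follows from $\|U_j\|_{L^2(\Omega)}^2\lesssim\mu_j^2\log k$. The lower bound follows from $w\ge U_1/2$ on $B(x_1,\sqrt\varepsilon\rho_1)$.

For the last claim, use $|x-\xi|\lesssim r$ in $D_0$ and $|w|\lesssim\mu^{m/2}|x-\xi|^{-m}$ outside $D_0$. ∎

## 4. The gradient of the reduced energy

Let $\mathcal J=J(u)$. For a vector field $X$ put
$$\mathcal D_Xu=X\cdot\nabla u+\tfrac m{2N}(\operatorname{div}X)\,u.$$
Identify a variation $(\dot x_j,\dot\mu_j)$ with the field $X_j=\dot x_j+(\dot\mu_j/\mu_j)(x-x_j)$. The last condition in (3.1) says that $\int\mu_j^{m/2}u(x_j+\mu_jy)\chi_l\,dy$ is constant. Hence $\int(\dot u+\mathcal D_{X_j}u)\chi_{jl}=0$, and
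$$d\mathcal J=\langle\gamma_z+e,\dot z\rangle-\sum_j\int S_j\,\mathcal D_{X_j}u.\tag{4.1}$$
The rescaled function $\mu_j^{m/2}u(x_j+\mu_jy)$ tends to $\sigma_jU$ in $L^1(B_1)$. Integrating by parts, we see that
$$(\dot x_j/\mu_j,\ \dot\mu_j/\mu_j)\longmapsto\Big(\int\chi_{jl}\,\mathcal D_{X_j}u\Big)_l\quad\text{is uniformly invertible.}\tag{4.2}$$
Therefore **critical points of $\mathcal J$ give solutions**. The same convergence shows that these solutions change sign and have $J(u)=m\int|u|^{2N/m}\gtrsim k$.

Define
$$\mathcal E=\sum\beta_jq_j-\sum_{i<j}q_iq_j|\omega_i-\omega_j|^{-m}.$$
In Euclidean terms,
$$\mathcal E=(1-\tau)A\mu^{m/2}+\sum_{j\ge1}\mu_j^{m/2}\big(U_0(x_j)-(1+\tau)A\big)-\sum_{1\le i<j}\frac{(\mu_i\mu_j)^{m/2}}{|x_i-x_j|^m}.\tag{4.3}$$

**Proposition 6.** $\|d_a\mathcal J-\kappa\,d_a\mathcal E\|=o(\varepsilon^m)$.

*Proof.* For $X=\rho_j\mathsf a+\mathsf b(x-x_j)$, Pohozaev's identity reads
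$$\int_{D_j}(-\Delta u-\lambda u-f(u))\,\mathcal D_Xu=\mathcal P(u)+\lambda\mathsf b\int_{D_j}u^2-\int_{\partial D_j}\big(\tfrac\lambda2u^2+F(u)\big)X\cdot\nu,$$
where $\mathcal P(u)=\int_{\partial D_j}\big(\frac12|\nabla u|^2X\cdot\nu-\partial_\nu u\,\mathcal D_Xu\big)$. By (2.5), the last integral in the identity is
$$O\big(\varepsilon^m(\varepsilon^2+\rho_j^2)(|\mathsf a|+|\mathsf b|)\big),\qquad\text{and}\qquad\varepsilon^2+\rho_j^2\lesssim\vartheta_j/\langle j\rangle.\tag{4.4}$$

*Moving one bubble $j\ge1$.* On $D_j$ the right side of (3.1) is $S_j+T$, where $T=S_0+\gamma_z+e$ satisfies $|T|+\rho_j|\nabla T|\lesssim(1+h^2)A_j$. Since $\int_{D_j}|u|\lesssim A_j\rho_j^N$, integration by parts bounds $\int_{D_j}T\mathcal D_Xu$ as in (4.4).

Put $H_j=A-U_0+\sum_{i\ne0,j}\mu_i^{m/2}|x-x_i|^{-m}$. Let $\tilde H_j$ be harmonic in $D_j$ with the same boundary values. Then $|H_j-\tilde H_j|+\rho_j|\nabla(H_j-\tilde H_j)|\lesssim\varepsilon^2A_j$.

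On $\partial D_j$, replacing each $U_i$, $i\ge1$, by $\mu_i^{m/2}|x-x_i|^{-m}$ makes an error of the same size. Also $|v-A|\lesssim Ar/\langle j\rangle$ and $|\nabla v|\lesssim A$ there. So $u-\mu_j^{m/2}|x-x_j|^{-m}-\tilde H_j$ obeys both bounds of Lemma 5(a).

For harmonic functions, $\mathcal P$ is independent of the radius. Shrinking the radius gives
$$\mathcal P\big(\mu_j^{m/2}|x-x_j|^{-m}+\tilde H_j\big)=\kappa\mu_j^{m/2}\,\mathcal D_X\tilde H_j(x_j).$$
Next, $u=U_j+O(A_j)$ on $D_j$, and $\|U\|_2^2=\kappa/24$ when $N=6$. Hence in all three dimensions
$$\lambda\int_{D_j}u^2=2\kappa\tau A\mu_j^2+O(\varepsilon^m\vartheta_j).$$
When $\mathsf b=0$, $\mathcal P$ involves only $\nabla u$. Comparing (4.1) with (4.3), we obtain for this variation
$$d\mathcal J-\kappa\,d\mathcal E=O\big(\varepsilon^m\vartheta_j(|\mathsf b|+|\mathsf a|/\langle j\rangle)\big).\tag{4.5}$$

*Dilating the whole cluster.* Take $X=x-\xi$ on $D_0$, and $T=\gamma_z+e$. On $\partial D_0$,
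$$u=A+\sum\sigma_j\mu_j^{m/2}|x-x_j|^{-m}+o(A)$$
in the rescaled $C^1$ norm. Sending the radius to infinity in the harmonic part gives $\mathcal P(u)=\frac m2\kappa A\sum\sigma_j\mu_j^{m/2}+o(\varepsilon^m)$. Lemma 5(b) and its proof give $\lambda\int_{D_0}u^2=2\kappa\tau A\sum\mu_j^2+o(\varepsilon^m)$. So $d\mathcal J-\kappa\,d\mathcal E=o(\varepsilon^m)$ for this variation too.

*A general variation.* If $\|\dot a\|=1$, then $\sum(\dot q_j/q_j)^2\lesssim1$ and $|\dot\omega_j|\lesssim\varepsilon\langle j\rangle^{1/2}$. Also $\rho_j|\nabla\log h(x_j)|\lesssim\langle j\rangle^{-1}$. So $\dot a$ is a bounded dilation of the cluster, plus individual motions with
$$|\mathsf a_j|\lesssim\langle j\rangle^{1/2},\qquad|\mathsf b_j|\lesssim|\dot q_j/q_j|+\langle j\rangle^{-1/2}.$$
By Cauchy–Schwarz, the errors (4.5) sum to $O(\varepsilon^m(\sqrt\varepsilon\log k+r))$. ∎

For fixed $(z,\xi)$, the map $(R,a)\mapsto(\mu,(x_j,\mu_j)_{j\ge1})$ is a submersion, because rotations supply the missing variations of $\eta_{k/3}$. Put $\Lambda=\frac{2\lambda}m\|w\|_2^2$.

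**Proposition 7.** *(a) If $A\gtrsim1$, then $d_{z,\xi,R}(\mathcal J-I)=O(\varepsilon^m)$.*

*(b) At any point where $d_{R,a}\mathcal J=0$, and for $|\dot z|\le A$, $|\dot\xi|\le1$,*
$$d\mathcal J=dI+\Lambda\,\big(d\log A+o(1)\big).$$

*Proof.* Let $\varrho=f(v+w)-f(v)-f'(v)w$, so that $\mathcal L_vw=\varrho+S+e$. We have $|\varrho|+|S|\lesssim w^2+\sum f(U_j)$. Let $\dot v=\partial_zv_z[\dot z]$. Since $\mathcal L_v\dot v\in E$ and $\Pi w=0$,
$$\langle e,\dot z\rangle=-\int(\varrho+S)\dot v.$$

Let $X$ be a conformal Killing field with bounded coefficients. The function $\mathcal F=F(v+w)-F(v)-f(v)w$ is homogeneous of degree $2N/m$ in $(v,w)$. Therefore
$$\operatorname{div}(\mathcal FX)=\big(f(v+w)-f(v)\big)\mathcal D_Xw+\varrho\,\mathcal D_Xv.$$
Multiply the equation for $w$ by $\mathcal D_Xw$ and integrate over a ball of fixed radius about $\xi$. By conformal invariance the Laplacian contributes only boundary terms. Near the boundary of this ball, $w$ and $\nabla w$ are $O(\mu^{m/2})$. Also $|e|+\|w\|_1\lesssim\mu^{m/2}$. We get
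$$\int S\,\mathcal D_Xw=\frac\lambda N\int(\operatorname{div}X)w^2+\int\varrho\,\mathcal D_Xv+O(\mu^m).$$
Consequently
$$\langle e,\dot z\rangle-\int S\,\mathcal D_Xu=-\frac\lambda N\int(\operatorname{div}X)w^2-\int(\varrho+S)(\dot v+\mathcal D_Xv)+O(\mu^m).\tag{4.6}$$

(a) With $a$ fixed, all bubbles move by one bounded infinitesimal similarity $X$. A rotation about $x_j$ contributes nothing to $\int\chi_{jl}\mathcal D_Xu$, by the constraints in (3.1). So the left side of (4.6) is $d(\mathcal J-I)$. The right side is $O(\|w\|_2^2+\mu^{m/2})=O(\varepsilon^m)$.

(b) With $y=x-\xi$, take
$$X=\dot\xi+\mathsf by+2(\mathsf c\cdot y)y-|y|^2\mathsf c,\qquad\operatorname{div}X=N(\mathsf b+2\mathsf c\cdot y).$$
Since $\|v\|_{C^3}\lesssim A$, there are bounded $\mathsf b,\mathsf c$ for which $\dot v+\mathcal D_Xv$ and its gradient vanish at $\xi$. Explicitly, $\mathsf b=-\frac2m\,d\log A$. Then $|\dot v+\mathcal D_Xv|\lesssim A|y|^2$. Moreover
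$$A\int|y|^2\sum f(U_j)\lesssim A\mu^{m/2}r^2\asymp\varepsilon^{m-2}\mu^2=o(\Lambda),\qquad\mu^m=o(\Lambda).$$
By Lemma 5(b), the right side of (4.6) is $\Lambda(d\log A+o(1))$.

By (4.2), there are variations $X_j$ with $\int\chi_{jl}\mathcal D_{X_j}u=\int\chi_{jl}\mathcal D_Xu$ for all $j,l$, and they satisfy $\dot x_0=\dot\xi+O(\mu^2)$. By (4.1) and stationarity, the left side of (4.6) equals $d_{z,\xi}\mathcal J[\dot z,\dot x_0]-dI[\dot z]$. Taking $\dot z=0$ shows that $\nabla_\xi\mathcal J=O(\Lambda)$. So $\dot x_0$ may be replaced by $\dot\xi$. ∎

## 5. The chain

The scaling $(p,\ell,\eta)\mapsto(s^mp,s\ell,s\eta)$ does not change the bubbles. We remove this freedom by setting
$$\Phi=\mathcal J-\kappa_k\,\zeta k\,t^{-m}(mt-m+1),\qquad t=L/k,\qquad\kappa_k=\frac{\kappa\,(\pi/k)^m}{4\zeta^2}.$$
The added term is stationary only at $t=1$. So $d_a\Phi=0$ implies $t=1$ and $d_a\mathcal J=0$.

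Put $Y_{ij}=\frac L\pi|\sin(\pi y_{ij}/L)|$, and define
$$\mathcal H(p,\ell)=\zeta\sum_j(2\beta_jp_j-m\ell_j+m-1)-\sum_i\sum_{l\ge1}p_ip_{i+l}\,y_{i,i+l}^{-m},$$
$$\mathcal Q(\eta)=\frac m2\sum_{i<j}\frac{p_ip_j}{Y_{ij}^m}\Big(\frac{|\eta_i-\eta_j|^2}{Y_{ij}^2}-\frac{2\pi^2}{L^2}\big(|\eta_i|^2+|\eta_j|^2\big)\Big).$$

**Lemma 8.** *On admissible sets, $\mathcal H$ is bounded in $C^3$ uniformly in $k$, and*
$$\kappa_k^{-1}d_{p,\ell}\Phi=d\mathcal H+O(\|\eta\|^2)+o(1),\qquad\kappa_k^{-1}d_\eta\Phi=d_\eta\mathcal Q+O(\|\eta\|^2)+o(1).$$

*Proof.* Replacing $\mathcal J$ by $\kappa\mathcal E$ in $\Phi$ gives $\kappa_kt^{-m}\mathcal M$, where
$$\mathcal M=\zeta\sum_j(2\beta_jp_j-m\ell_j+m-1)-\sum_{i<j}p_ip_j\Big(n_in_jY_{ij}^2+|\eta_i-\eta_j|^2+\tfrac{L^2}{4\pi^2}(n_i-n_j)^2\Big)^{-m/2}.$$
For $l<k/2$, the term $(i,i+l)$ is $l^{-m}$ times a uniformly smooth function of
$$p_i,\quad p_{i+l},\quad y_{i,i+l}/l,\quad L/k,\quad(\eta_{i+l}-\eta_i)/l,\quad\eta_i/k.$$
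Each of these is a uniformly bounded linear map from the space of chains to $\ell^2(\mathbb Z/k\mathbb Z)$. As $\sum l^{-m}<\infty$, the second and third derivatives of $\mathcal M$ are bounded. The same argument applies to $\mathcal H$.

At $\eta=0$, the corresponding terms of $\mathcal M$ and $\mathcal H$ differ by $O(l^{2-m}k^{-2})$ in $C^1$. Including the tail $l>k/2$ of $\mathcal H$, we find that $\mathcal M-\mathcal H=O(1)$ there, with gradient $O(k^{-1/2})$.

At $a_*$ we have $\mathcal H=2\zeta(\beta_0-1)$ and $d\mathcal H=2\zeta(\beta_0-1)\,dp_0$. Thus both functions are bounded in $C^3$. Finally, $|t-1|+\|dt\|\lesssim k^{-1/2}$, and $\mathcal M$ is even in $\eta$ with quadratic part $\mathcal Q$. Apply Proposition 6. ∎

Split $\eta=\eta^++\eta^-$, where $\eta^+_{2k/3}=0$ and $\eta^-_j=(1-|3j/k-2|)_+\,\eta_{2k/3}$ for $0\le j\le k$.

**Lemma 9.** *For large $k$, $\mathcal Q(\eta^+)\gtrsim\|\eta^+\|^2$ and $-\mathcal Q(\eta^-)\gtrsim\|\eta^-\|^2$.*

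*Proof.* The numbers $\sum_{j\ne i}p_ip_jY_{ij}^{-m}$ differ from $2\zeta$ by a sequence of $\ell^1$ norm $O(\sqrt k)$, and $|\eta_i|^2\le k\|\eta\|^2$. So the negative part of $\frac2m\mathcal Q$ is
$$-4\pi^2\zeta k^{-2}\sum|\eta_i|^2+o(\|\eta\|^2).$$

For $\eta^-$, the positive part is at most $(\zeta+o(1))\|\eta^-\|^2$, by dominated convergence in $l$. Also $\sum|\eta_i^-|^2=(\frac1{27}+o(1))k^2\|\eta^-\|^2$. The second claim follows from $4\pi^2>27$.

For $\eta^+$, keep only the nearest-neighbour terms $\mathcal A=\sum\alpha_j^2|\eta^+_{j+1}-\eta^+_j|^2$ of the positive part. Here $\alpha_j\asymp1$ and $\sum(\alpha_j-1)^2\lesssim1$. The sequence starting at 0 with increments $\alpha_j(\eta^+_{j+1}-\eta^+_j)$ is uniformly within $O(\|\eta^+\|)$ of $\eta^+$ on $[0,k]$. Subtract its piecewise affine interpolant at $0,k/3,2k/3,k$, and apply the discrete Poincaré inequality on each third. This gives
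$$\mathcal A\ge9\pi^2k^{-2}\sum|\eta_i^+|^2-o(\|\eta^+\|^2).$$
The first claim follows from $4\zeta\le2\pi^2/3<9$. ∎

The function $\mathcal H(p,\cdot)$ is concave, and uniformly so on admissible sets because of the terms $l=1$. It tends to $-\infty$ when a gap $\ell_n$ tends to $0$ or $\infty$. Its unique maximizer $\ell^*(p)$ is characterized by
$$\sum_{i\le n<j}p_ip_j\,y_{ij}^{-m-1}=\zeta\quad\text{for every }n\qquad(i,j\in\mathbb Z).\tag{5.1}$$
For admissible $p$, the term $(n,n+1)$ shows that $\ell_n^*\gtrsim1$. The left side is then $O((\ell_n^*)^{1-m})$, so $\ell^*_n\lesssim1$. Uniform concavity gives $\|\ell^*(p)-1\|\lesssim\|p-1\|$ and bounds the first two derivatives of $\ell^*$. Put
$$\mathcal G(p)=\mathcal H(p,\ell^*(p)).$$

**Lemma 10.** *If $N\le5$, there are $c,\delta_0>0$, independent of $k$, such that $d\mathcal G(p)[p-1]\ge c\|p-1\|^2$ for $\|p-1\|\le\delta_0$.*

*Proof.* Since $d\mathcal G(1)=0$ and $\mathcal G$ is bounded in $C^3$, it suffices to show that $d^2\mathcal G(1)$ is uniformly positive. Let $g(\theta)=\sum_{l\ge1}(1-\cos l\theta)\,l^{-m-2}$. On the Fourier mode $\dot p_j=\hat pe^{\mathrm ij\theta}$, $\dot\ell_j=\hat\ell e^{\mathrm i(j+1/2)\theta}$, the quadratic part of $\mathcal H$ per site is
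$$-g''|\hat p|^2+\frac{mg'}{\sin(\theta/2)}\operatorname{Re}\big(\hat p\,\overline{\hat\ell}\,\big)-\frac{m(m+1)g}{4\sin^2(\theta/2)}|\hat\ell|^2,$$
with coefficients extended continuously to $\theta=0$. Maximizing over $\hat\ell$ leaves the symbol
$$\frac m{m+1}\frac{g'^2}g-g''.$$
It is continuous on $[0,\pi]$ and equals $\zeta\frac{m-1}{m+1}>0$ at $0$. On $(0,\pi)$,
$$-g'''=\sum_{l\ge1}\frac{\sin l\theta}{l^{m-1}}=\frac1{(m-2)!}\int_0^\infty\frac{s^{m-2}e^{-s}\sin\theta}{|1-e^{-s+\mathrm i\theta}|^2}\,ds>0.$$
Hence $(g'^2-2gg'')'=-2gg'''>0$, and $g'^2>2gg''$ on $(0,\pi]$. So the symbol is positive on $[0,\pi]$. ∎

When $N=6$, the coefficient $\beta_0$ can be far from 1, and we need a global estimate.

**Lemma 11.** *Let $N=6$ and $\beta_0\ge\beta>0$. If $\mathcal G(p)\le C_0$, then $\|p-1\|\le C_1$, where $C_1$ depends only on $C_0$ and $\beta$.*

*Proof.* Put $s_j=\sqrt{p_j}$ and use the trial gaps $\ell_j=(s_j+s_{j+1})/2$. The intervals $I_j$ of length $s_j$ centred at $y_j$ then tile $\mathbb R$. With $\Sigma=\sum(s_j-1)^2$, we first prove
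$$\mathcal B(s):=\sum_i\sum_{l\ge1}s_i^2s_{i+l}^2\,y_{i,i+l}^{-4}\le\zeta k+2\Sigma.\tag{5.2}$$

By the AM–GM inequality, $\mathcal B\le\frac12\sum_i\sum_{j\in\mathbb Z\setminus\{i\}}s_i^3s_jy_{ij}^{-4}$. For $|i-j|\ge2$, Taylor expansion about $y_j$ gives
$$s_jy_{ij}^{-4}=\int_{I_j}|y-y_i|^{-4}dy-\sum_{n=6,8,\dots}c_ns_j^{n-3}y_{ij}^{-n},\qquad c_n>0.$$

*The integrals and nearest neighbours.* Write $s_i:s_{i+1}=(1+\omega):(1-\omega)$ and $x=\omega^2$. The terms attached to the gap $(i,i+1)$ total
$$1-x^2+\frac43\Big[\Big(\frac{1+\omega}{3-\omega}\Big)^3+\Big(\frac{1-\omega}{3+\omega}\Big)^3\Big]=1-x^2+\frac{8(3+x)\big((3+x)^2+48x\big)}{3(9-x)^3}.$$
The last fraction has nonnegative Taylor coefficients, begins with $\frac8{81}+\frac{160}{243}x$, and equals $\frac43$ at $x=1$. So the total is at most $\frac{89}{81}+\frac23x$.

The squared distance from $(1,1)$ to the line spanned by $(s_i,s_{i+1})$ is $2x/(1+x)\ge x$. Hence $x\le(s_i-1)^2+(s_{i+1}-1)^2$, and these terms sum to at most $\frac{89}{81}k+\frac43\Sigma$.

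*The series.* Let $l=|i-j|$, $\bar y=y_{ij}/l$ and $\Delta=(s_i-1)^2+(s_j-1)^2$. We claim that
$$s_i^3s_j^{n-3}\bar y^{-n}\ge1+3s_i+(n-3)s_j-n\bar y-3n\Delta.$$
If $s_i,s_j\ge\frac13$, this follows from $X\ge1+\log X$, from $\log\bar y\le\bar y-1$, and from $\log s\ge(s-1)-(s-1)^2$ for $s\ge\frac13$. Otherwise $\Delta\ge\frac49$ and $\max(s_i,s_j)\le\frac52\Delta$, so the right side is negative.

Summing over $i$ with $j-i$ fixed, the linear terms cancel and we get at least $k-6n\Sigma$. Here $\zeta=\pi^4/90$, and
$$\sum_{l\ge2}\sum_nc_nl^{-n}=\tfrac{89}{81}-\zeta,$$
$$\sum_{l\ge2}\sum_nnc_nl^{-n}=\sum_{l\ge2}\Big(l\big[(l-\tfrac12)^{-4}-(l+\tfrac12)^{-4}\big]-4l^{-4}\Big)=\tfrac{16}{81}+11\zeta-12<\tfrac19.$$
This proves (5.2).

Now replace $s_0$ by $\min(s_0,1)$. This can only increase the terms of $\mathcal B$ not involving the site $0$. Since $s_j\le2y_{0j}$, the original terms involving that site total at most $4s_0^2\int_{s_0/2}^\infty y^{-3}dy=8$. Applying (5.2) to the modified sequence gives
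$$\mathcal G(p)\ge(2\zeta-2)\sum_{j\ne0}(s_j-1)^2+2\zeta\beta s_0^2-4\zeta s_0-10.$$
Since $\zeta>1$, the lemma follows. ∎

## 6. Proof of Theorem 3

Let $M^+$ be a compact subset of a manifold and $M^-$ a compact subset of a Euclidean space, both nonempty. Suppose each is defined by finitely many $C^1$ inequalities $g\le0$. Suppose also that at each point some vector makes $dg<0$ for all active constraints.

For a $C^1$ function $\Phi$, call $(x,y)\in M^+\times M^-$ an *equilibrium* if $-d_x\Phi$ and $d_y\Phi$ are nonnegative combinations of the active $dg$ of $M^+$ and of $M^-$, respectively. An equilibrium with no active constraint is a critical point.

**Lemma 12.** *For any $x_*\in M^+$ there is an equilibrium with $\Phi\le\max_{M^-}\Phi(x_*,\cdot)$.*

*Proof.* Suppose this compact sublevel set contains no equilibrium. By Farkas' lemma, a small perturbation and a partition of unity, there is a smooth field $Y$ near it with $d\Phi[Y]<0$ that points strictly into $M^+$ and strictly out of $M^-$ at all active constraints. The trajectory from $(x_*,y)$ reaches $M^+\times\partial M^-$ at a finite time that depends continuously on $y$. This retracts $M^-$ onto its boundary, contradicting Brouwer's theorem. ∎

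### The chain variables

Use $\tilde\ell=\ell-\ell^*(p)$ in place of $\ell$. In all cases, $M^+$ contains the factors
$$R\in SO(N),\qquad p\in P,\qquad\|\eta^+\|\le\delta,$$
and $M^-$ contains the factors $\|\tilde\ell\|\le\delta$ and $\|\eta^-\|\le\delta$. For $N\le5$, let $P=\{\|p-1\|\le\delta_0\}$. For $N=6$, the set $P$ is chosen below. We fix $P$ first, then a small $\delta$, and then take $k$ large.

At an equilibrium, Lemmas 8 and 9 and concavity in $\ell$ give
$$0\ge\kappa_k^{-1}d_\eta\Phi[\eta^+-\eta^-]\ge c\big(\|\eta^+\|^2+\|\eta^-\|^2\big)-C\delta^3-o(1),$$
$$0\le\kappa_k^{-1}d_{\tilde\ell}\Phi[\tilde\ell]\le-c\|\tilde\ell\|^2+C\delta^3+o(1).$$
So the constraints on $\eta^\pm$ and $\tilde\ell$ are inactive. Moreover
$$\kappa_k^{-1}d_p\Phi=d\mathcal G+O(\delta)+o(1).\tag{6.1}$$
For $N\le5$, Lemma 10 shows that the constraint on $p$ is inactive too.

### The background in cases (i) and (ii)

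Let $c_*$ be the value of $J$ on $\mathcal K$. We construct a background family with coordinates $z=(z',z'')\in Z\times B$. Here $Z$ is a compact connected manifold with boundary, $B$ is a closed ball about $0$, and:

- $I(z',\cdot)$ is uniformly concave, with its maximum at $0$;
- $I(z',0)\ge c_*$, with equality exactly when $v_{(z',0)}\in\mathcal K$;
- equality holds at some $z'_*\in Z$, and nowhere on $\partial Z$.

For a nondegenerate $u_*$, take $E=\{0\}$, with $Z$ and $B$ points.

Otherwise $\mathcal K$ consists of ground states and is compact in $C^3(\bar\Omega)$. In case (ii) this follows from the compactness of minimizing sequences below the Sobolev level [4] and elliptic regularity. Take $M>\sup_{\mathcal K}\|u\|_\infty$. Let $E$ be spanned by all eigenfunctions with eigenvalue up to a number larger than $\lambda+f'(M)$, so large that $\Pi\mathcal K\cap E^-=\emptyset$.

Then $J$ is strictly convex on each set $\{\Pi v=z,\ \|v\|_\infty<M\}$. For $z$ near $\Pi\mathcal K$, the implicit function theorem gives its minimizer $v_z$. This is a background family.

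For $u\in\mathcal K$, $y\in E^-$ and $V=f(u)/u$, the equation gives
$$J''(u)[su+y,su+y]\le-\int Vy^2-\tfrac4m\int V(su+y)^2<0\qquad\text{if }(s,y)\ne0.$$
Since $I\circ\Pi\le J$ near $u$, with equality at $u$, the form $I''(\Pi u)$ is negative definite on $\mathbb R\Pi u+E^-$.

Write $z=sz'+y$, with $s>0$, $y\in E^-$ and $z'$ a unit vector orthogonal to $E^-$. The map $u\mapsto z'$ is injective on $\mathcal K$. Indeed, in case (ii), $\Pi\tilde u=s\Pi u$ with $s<1$ would give $c_*=J(\tilde u)\le J(su)<c_*$.

For $z'$ near the image of $\mathcal K$, let $z''$ be the displacement of $(s,y)$ from the nearby maximum point of $I$. At $z''=0$ we have $v_z\in\mathcal N$, because $J'(v_z)=I'(z)\circ\Pi$. Take for $Z$ a component, meeting the image of $\mathcal K$, of a small smooth neighbourhood of that image. The three properties follow.

Next we choose a compact connected region $\Xi\subset\Omega$ for $\xi$.

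- In case (i), assume $\max u_*=\|u_*\|_\infty$. Let $\Xi$ be a component of $\{u_*\ge\theta\}$, where $\theta\in(0,\max u_*)$ is a regular value, with $\theta>\lambda/48$ if $N=6$.
- In case (ii), let $\Xi=\{\xi\in\Omega:\operatorname{dist}(\xi,\partial\Omega)\ge\theta\}$ with $\theta$ small, and use Hopf's lemma.

After shrinking $Z$ and $B$, all $(z,\xi)$ are admissible and
$$\partial_\nu v_z<0\quad\text{on }\partial\Xi.\tag{6.2}$$

### Conclusion in cases (i) and (ii)

Add the factor $Z$ to $M^+$ and the factor $B\times\Xi$ to $M^-$. Integrate Proposition 7(a) at $a=a_*$, and then integrate Lemma 8 in $a$. For a constant $C_k$ this gives
$$\Phi=C_k+I(z)+\kappa_k\big(\mathcal G(p)+O(1)\big).$$
The bound on the $O(1)$ term does not depend on $P$, once $\delta$ is small and $k$ is large.

Apply Lemma 12 with $x_*$ given by $z'=z'_*$, $R=\mathrm{Id}$, $p=1$ and $\eta^+=0$. We obtain an equilibrium with
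$$I(z)-c_*+\kappa_k\mathcal G(p)\le C\kappa_k.$$
Concavity and Proposition 7(a) give $z''=O(\varepsilon^m)$. So $z''$ is interior and $I(z)=I(z',0)+o(\kappa_k)$. It follows that $I(z',0)\to c_*$. Hence $z'$ is interior and $\operatorname{dist}(v_z,\mathcal K)\to0$. It also follows that $\mathcal G(p)\le C_0$, with $C_0$ independent of $P$.

*The constraint on $p$ when $N=6$.* Take $C_1$ from Lemma 11 and set
$$n_0=\lceil4C_1^2\rceil,\qquad c_2=6^{-n_0}/4,\qquad P=\{\|p-1\|\le C_1+1,\ p_j\ge c_2\text{ for all }j\}.$$
The first constraint is inactive by Lemma 11. With positions given by $\ell^*(p)$, we have $\partial_j\mathcal G=2\zeta\beta_j-V_j$, where $V_j=\sum_{n\in\mathbb Z\setminus\{j\}}p_ny_{nj}^{-4}$. By (6.1), up to errors $O(\delta)+o(1)$,
$$V_j\le2\zeta\ \text{ for all }j,\qquad V_i=2\zeta\ \text{ if }i\not\equiv0\text{ and }p_i>c_2.$$

Take such an $i$, and let $j=i\pm1$. The potential $\sum_{n\ne i,j}p_n|y-y_n|^{-4}$ is convex between $y_i$ and $y_j$. Subtracting two consecutive equations (5.1) shows that its derivative at $y_i$ in the direction of $y_j$ is $-4p_jy_{ij}^{-5}$. Therefore
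$$V_j\ge V_i+(p_i-5p_j)\,y_{ij}^{-4}.$$
For small $\delta$ and large $k$ this gives $p_j\ge p_i/6$.

At most $n_0$ sites per period have $p_j<\frac12$. Each is reached in at most $n_0$ steps from a site with $p_i\ge\frac12$, without stepping from a multiple of $k$. By induction, $p_j\ge2c_2$ for all $j$. So all constraints on $p$ are inactive.

*The constraint on $\xi$.* In every dimension we now have $d_{R,a}\mathcal J=0$. Proposition 7(b) gives
$$\nabla_\xi\Phi=\Lambda\big(\nabla\log v_z(\xi)+o(1)\big).$$
If $\xi\in\partial\Xi$, this has negative outward component by (6.2), which is impossible at an equilibrium. So we have a critical point of $\mathcal J$. Since $\|w\|_2\to0$, cases (i) and (ii) are proved.

### Case (iii)

Let $E$ be the eigenspace of $\lambda$. The implicit function theorem gives a background family with $v_z=z+O(|z|^3)$ and $\partial_zv_z=\mathrm{Id}+O(|z|^2)$. Put $s=\|z\|_{L^4}$ and $\Upsilon(z,\xi)=z(\xi)/s$, and fix a regular value $\theta\in(0,\max\Upsilon)$. Add to $M^-$ the factor
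$$\{(z,\xi):\ \varepsilon^{3/4}\le s\le\varepsilon^{1/2},\ \Upsilon\ge\theta\}.$$
These configurations are admissible, with $A\asymp s$ and $\Lambda\asymp\varepsilon^4s^{-2}\log k$. In particular $s^6=o(\Lambda)$.

Measure variations by $|\dot z|/s+|\dot\xi|$. Then $dI=-8s^4\,d\log s+O(s^6)$. At an equilibrium the chain constraints are inactive, so Proposition 7(b) gives
$$d_{z,\xi}\Phi=(\Lambda-8s^4)\,d\log s+\Lambda\,d\log\Upsilon+o(\Lambda).$$

- If $\Upsilon=\theta$, increasing $\Upsilon$ at fixed $s$ increases $\Phi$.
- If $s=\varepsilon^{3/4}$, then $\Lambda\gg s^4$, and enlarging $z$ radially increases $\Phi$.
- If $s=\varepsilon^{1/2}$, then $\Lambda\ll s^4$, and shrinking $z$ radially increases $\Phi$.

Each case contradicts equilibrium. So we again have a critical point, and $\|u\|_2\to0$. ∎

## 7. Proofs of Theorems 1 and 2

We return to the normalization of (BN).

**Proof of Theorem 1.** If $\lambda<\lambda_1$, use Theorem 3(ii). If $N=4$ and $\lambda$ is an eigenvalue, use Theorem 3(iii). In the remaining cases ground states exist, and they change sign because $\lambda\ge\lambda_1$. Either there are infinitely many of them, or Theorem 3(i) applies. ∎

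**Proof of Theorem 2(a).** Let $u_*$ be a positive ground state. Testing with the first eigenfunction gives $\lambda+\max u_*>\lambda_1$. Hence $2\max u_*>2(\lambda_1-\lambda)\ge\lambda$. Either there are infinitely many ground states, or Theorem 3(i) applies. ∎

For part (b) we show that compactness holds below the threshold.

**Proposition 13.** *Let $N=6$, and suppose all solutions of (BN), including $0$, are nondegenerate. Then some solution has $2\|u\|_\infty\ge\lambda$.*

*Proof.* Suppose not. The solutions then form a compact discrete set, so there are finitely many.

Let $f_n(s)=|s|s$ for $|s|\le n$, and $f_n(s)=(n|s|)^{1/2}s$ otherwise. Let $F_n$ be its primitive and $J_n$ the corresponding energy. Then $\frac13sf_n\le F_n\le\frac25sf_n$ and $J_n\le J_1$. Each $J_n$ is even and satisfies the Palais–Smale condition.

By the symmetric mountain pass theorem [2], $J_n$ has at least $M-\dim E^-$ pairs of critical points with energy at most $C_M$. Here $C_M$ is the maximum of $J_1$ on the span of the first $M$ eigenfunctions. So it suffices to show that any critical points $u_n$ of $J_n$ with bounded energy solve (BN) for large $n$.

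Such a sequence is bounded in $H_0^1$. Along a subsequence it converges weakly to a solution $u$, and $w=u_n-u\to0$ in $L^2$. By the standard small-energy regularity estimate, $u_n$ is locally bounded outside a finite set $\Sigma\subset\bar\Omega$. We have
$$(-\Delta-\lambda-2|u|)w=\varrho:=f_n(u+w)-|u|u-2|u|w,$$
and $|\varrho|\le w^2$ for large $n$. Nondegeneracy and duality give $\|w\|_1\lesssim\|\varrho\|_1\le\|w\|_2^2$. Local elliptic estimates then give $|w|+|\nabla w|\lesssim\|w\|_2^2$ away from $\Sigma$.

Around each $\bar x\in\Sigma$ take a small ball $B$ and let $X=x-x'$. If $\bar x$ is interior, let $x'=\bar x$. Otherwise, as in [9], take $x'$ slightly outside $\Omega$ along the normal, so that $X\cdot\nu\le0$ on $B\cap\partial\Omega$. Since $2\|u\|_\infty<\lambda$, we can arrange that $|2u+X\cdot\nabla u|\le\lambda-c$ on $B\cap\Omega$, with $c>0$.

Pohozaev's identity for $w$ reads
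$$\int_{B\cap\Omega}\Big(\lambda w^2+(2u+X\cdot\nabla u)\varrho+6F_n(u_n)-2u_nf_n(u_n)\Big)=\frac12\int_{B\cap\partial\Omega}|\nabla w|^2X\cdot\nu+O(\|w\|_2^4).$$
The integrand on the left is at least $cw^2$. Summing over $\Sigma$ and adding the rest of $\Omega$ gives $\|w\|_2^2\lesssim\|w\|_2^4$. So $w=0$ for large $n$. ∎

**Proof of Theorem 2(b).** Fix $\lambda$. The domains carrying a nondegenerate solution with $2\|u\|_\infty>\lambda$ form an open set, by the implicit function theorem. By Theorem 3(i), it suffices to show that this set is dense.

We use the transversality argument of Saut and Temam [16]; see also [15, §3]. Pull the equation back by $\mathrm{Id}+\theta$, with $\theta\in C^4$ small. At a solution $u\ne0$, the derivative in $\theta$, paired with an element $\varphi\ne0$ of the kernel of the linearization, is
$$\pm\int_{\partial\Omega}(\theta\cdot\nu)\,\partial_\nu u\,\partial_\nu\varphi.$$
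By unique continuation, neither normal derivative vanishes on an open piece of $\partial\Omega$. So the full derivative is onto. By the Sard–Smale theorem, all nonzero solutions are nondegenerate for a residual set of $\theta$. The condition that $\lambda$ is not an eigenvalue is open and, by dilation, dense.

After an arbitrarily small deformation, Proposition 13 therefore gives a nondegenerate solution $u$ and a point $\xi$ with $2u(\xi)\ge\lambda$. Under a further deformation $\theta$, the derivative of $u(\xi)$ is the same boundary integral, with $\varphi$ replaced by the Green function of the linearized operator with pole $\xi$. By unique continuation, it is positive for some $\theta$. So one more arbitrarily small deformation gives $2u(\xi)>\lambda$. ∎
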